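\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title{3-dimensional projective structures with essential vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

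\begin{abstract}
A projective vector field is essential if it preserves none of the connections that have the given unparametrised geodesics. The projective Lichnerowicz problem asks whether a closed manifold with such a field has to be projectively flat. We prove this for all real-analytic projective structures in dimension~3, without assuming that they come from a metric. In every dimension, we also show that a projective vector field of a non-flat analytic structure is linearisable at each of its zeros.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Basic definitions and description of the problem}

Two torsion-free connections on a manifold $M$ are \emph{projectively equivalent} if their geodesics agree as unparametrised curves. An equivalence class is a \emph{projective structure}. It is \emph{analytic} if it is locally represented by real-analytic connections, and \emph{flat} if its geodesics are straight lines in suitable local coordinates.

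\begin{definition}
A vector field is \emph{projective} if its local flow preserves the projective structure. It is \emph{inessential} if the flow preserves some smooth connection in the class, and \emph{essential} otherwise.\footnote{When a metric is fixed, as in \cite{MV}, the word essential is also used for the weaker property of not being homothetic.}
\end{definition}

Lie's problem asks for the local structures that have projective vector fields. Its global counterpart, which goes by the name of Lichnerowicz, is the following question: \emph{is a closed projective manifold with an essential vector field flat?} Near a point where it does not vanish, every projective vector field preserves a connection. The question is therefore one about the global dynamics of the flow.

\subsection{State of the art}

Most of what is known concerns projective classes of metrics. Lie's problem is solved for surfaces, see \cite{BMM,Mat12,MMS}, and Manno and Vollmer \cite{MV} treat 3-dimensional Levi-Civita metrics. On a closed Riemannian manifold, a non-affine projective vector field forces constant positive curvature \cite{Mat07}. On a closed Lorentzian manifold there is no such field \cite{BMR}. These results rest on the action of the field on the finite-dimensional space of solutions of the metrisability equation. A general projective structure has no such solutions.

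For general connections the question is raised in \cite{Zeg16} and discussed in \cite{MelSurvey}. The answers we know of need a zero of special type. Nagano and Ochiai \cite{NO} obtain flatness near a zero with vanishing linear part, see also \cite{CM,MN}. Ma \cite{Ma} treats non-linearisable zeros for Riemannian 3-manifolds and for closed pseudo-Riemannian manifolds. He notes that the local question is open in general, even for metrics.

The closest results are in conformal geometry. Frances and Melnick \cite{FM} prove the Lorentzian Lichnerowicz conjecture for closed analytic 3-manifolds, and a local version is in \cite{DFMPZ}.

\subsection{A first look at the results}

\begin{theorem}\label{thm:main}
Let $M$ be a closed connected 3-manifold with an analytic projective structure. If $M$ admits an essential projective vector field, then the structure is flat.
\end{theorem}

One cannot conclude that $M$ is covered by the sphere.

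\begin{example}
Divide $(\R^2\setminus0)\times(\R^2\setminus0)$ by the positive scalars and by $(x,y)\mapsto(x,2y)$. The quotient is a flat projective 3-torus. The field $x_1\partial_{x_2}+y_1\partial_{y_2}$ acts parabolically on a geodesic through its zero $[0:1:0:1]$. It is not linearisable there, and so it is essential.
\end{example}

The first step of the proof works in any dimension. It settles the local question in the analytic category.

\begin{theorem}\label{thm:local}
Let $M$ be a connected manifold of dimension at least $2$ with a non-flat analytic projective structure. Then every projective vector field is linear in suitable normal coordinates around each of its zeros.
\end{theorem}

Theorem~\ref{thm:main} is a statement about one vector field at a time. We make no claim about essential groups all of whose flows are inessential, about $C^\infty$ structures, or about closed manifolds of higher dimension.

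\subsection{Structure and strategy of the paper}

We assume that $M$ is not flat and construct a connection preserved by a given projective field $X$. Section~\ref{sec:prelim} introduces the Thomas cone and proves Theorem~\ref{thm:local}. In Section~\ref{sec:reducing} we attach to the curvature a parallel subbundle of rank $\ell\le3$. It is non-zero as soon as local symmetries contract some direction without expanding any. The cases $\ell\ge2$, $\ell=1$ and $\ell=0$ are treated in Sections~\ref{sec:reducing}, \ref{sec:one} and~\ref{sec:zero}.

Several ideas come from earlier work. Sorting the cases by the local centraliser of $X$, with the help of Gromov's theory \cite{Gro}, follows \cite{FM}. Obtaining totally geodesic surfaces from non-expanded directions is due to Zeghib \cite{Zeg99}. Lemma~\ref{la:discs} adapts the principle that holomorphic curvature vanishes along rational curves, cf.~\cite{BM}.

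We write $a_j\lesssim b_j$ if $a_j/b_j$ is bounded, and $a_j\asymp b_j$ if in addition $b_j\lesssim a_j$. We pass to subsequences without comment.

\section{Preliminaries}\label{sec:prelim}

From now on $M$ is a closed connected 3-manifold with a non-flat analytic projective structure, and $X$ is a projective vector field with flow $\varphi_s$. The field $X$ is automatically analytic. If the flow is relatively compact in the projective group, averaging gives an invariant connection. \emph{We assume that it is not.} The flow is then a closed subgroup isomorphic to $\R$.

\subsection{The Thomas cone}

The following facts are standard, see \cite{CS}. The projective structure determines a principal $\R_+$-bundle $M^\sharp\to M$, with fundamental field $E$. It carries a torsion-free Ricci-flat connection $\nabla$ with $\nabla E=\mathrm{Id}$ and a parallel density. The curvature $R$ vanishes identically if and only if $M$ is flat.

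We fix an analytic section of $M^\sharp$, let $\T$ be the restriction of $TM^\sharp$ to it, and choose a norm on $\T$. Then $TM=\T/\R E$. We regard $R_k=\nabla^kR$ as a $\T$-valued function of $k+3$ vectors. The tensor $R$ vanishes if one of its arguments is $E$, and
\begin{equation}\label{eq:euler}
R_{k+1}(E,\dots)=-(k+2)R_k .
\end{equation}

Connections in the projective class correspond equivariantly to \emph{splittings}. These are sections of $\T^*$ with value $1$ on $E$, or equivalently fields of hyperplanes complementary to $E$. Invariant splittings can be glued by invariant partitions of unity.

A local projective transformation sending $x$ to $y$ lifts to the cone. It gives a linear map $g\colon\T_x\to\T_y$ with $gE=E$ that carries each $R_k(x)$ to $R_k(y)$, and it is determined by $g$. We use the same letter for both. The projective group acts properly on the bundle of frames of $\T$ with first vector $E$.

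The lift of $X$ is an affine vector field. The endomorphism $A=\nabla X$ satisfies
\begin{equation}\label{eq:killing}
AE=X,\qquad \nabla_vA=R(v,X),\qquad \tr A=0 .
\end{equation}
Zeros and wedge products of vector fields always refer to $M$, not to the cone.

\subsection{Linearisation}

\begin{lemma}\label{la:discs}
There is $\delta>0$ such that no local projective transformation $g$ and no vector $v$ satisfy $|v|<\delta$ and $|gv-E|<\delta$. In particular, if $v_j$ is bounded and $g_jv_j$ is bounded modulo $E$, then $g_jv_j$ is bounded.
\end{lemma}

\begin{proof}
For $u\in\T_x$ near $E$, let $\rho_x(u)$ be the curvature at $\exp(u-E)$, transported back along the radial geodesic. This function is homogeneous of degree $-2$. By compactness it is holomorphic on a complex ball around $E$ whose radius $3\delta$ does not depend on $x$.

Given $g$ and $v$ as in the statement, near $z=0$ we have
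\[
\rho_x(E+zv)=(1+z)^{-2}\;g^{-1}\cdot\rho_y\Big(E+\frac{z}{1+z}(gv-E)\Big).
\]
The left side is holomorphic for $|z|<3$. The right side is holomorphic for $|z|<3|1+z|$ and tends to $0$ at infinity. These two domains cover $\C$ and have connected intersection, so both sides vanish. The conditions on $v$ are open. Hence $\rho_x=0$ and $M$ is flat, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
For transformations fixing a given point, the proof of Lemma~\ref{la:discs} uses neither compactness nor the dimension. At a zero $x$, the flow acts on $\T_x$ as $e^{sN}$ with $NE=0$. If $E=Nv$ for some $v$, then $e^{sN}(v/s)=E+v/s$, which contradicts the lemma for large $s$. So some hyperplane contains the image of $N$ but not $E$. In the normal coordinates given by this hyperplane the flow is linear.
\end{proof}

\subsection{Local symmetries}

We call a set \emph{definable} if it is globally subanalytic, see \cite{BiMi}. A definable set has finitely many components. Its frontier has smaller dimension, and each frontier point is the end of an arc in the set.

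\begin{proposition}[\cite{Amo,Gro}; see also \cite{MelFrob,Pec} and {\cite[Section 3]{FM}}]\label{prop:gromov}
Consider the local automorphisms of an analytic rigid structure of algebraic type on a compact manifold.
\begin{enumerate}
\item Germs of infinitesimal automorphisms continue along all paths.
\item Equivalence of two points is decided by jets of a fixed finite order. Consequently the isotropy groups are real algebraic, and the jets of local automorphisms form a definable set.
\item The orbits are definable submanifolds. Their components are the orbits of the infinitesimal automorphisms.
\end{enumerate}
\end{proposition}

The same holds for a transverse structure of a foliation of $M$, represented on finitely many relatively compact transversals. We write $\cZ$ for the pseudogroup of local projective transformations that preserve $X$, and $\z$ for its Lie algebra. It is an algebra of vector fields on the universal cover $\widetilde M$, with $X$ in its centre.

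\subsection{Totally geodesic surfaces}

\begin{lemma}\label{la:geodesic}
Let $g_j\in\cZ$ have source $x$. Suppose that the limits of those sequences $v_j\in\T_x$ for which $g_jv_j$ is bounded form a hyperplane $W$. Then $\exp W$ projects to a totally geodesic surface. It is tangent to $X$, and to every $Z\in\z$ whose images under the $g_j$ have bounded jets.
\end{lemma}

\begin{proof}
The tensors $R_k$, $A$ and $\nabla Z$ have bounded images, so they map arguments in $W$ to $W$. In normal coordinates on the cone, the Taylor coefficients of the Christoffel symbols, of $X$ and of $Z$ are compositions of these tensors and of $E\in W$.
\end{proof}

\begin{lemma}\label{la:foliation}
Let $F$ be a non-singular analytic foliation of $M$ by totally geodesic surfaces. Suppose that $F$ has local first integrals $\theta$, given up to $\theta\mapsto a\theta+b$, whose family is preserved by $\varphi_s$. Then $X$ is inessential. This applies if $X$ is tangent to $F$ and the compact leaves are dense.
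\end{lemma}

\begin{proof}
For any connection in the class, the Hessian of $\theta$ vanishes on $F\times F$. It therefore equals $\Upsilon\otimes d\theta+d\theta\otimes\Upsilon$ for a unique $\Upsilon$. So exactly one connection in the class makes $d\theta$ parallel.

The union of the compact leaves is closed \cite{Hae}. If it is dense, the leaf space is a 1-dimensional orbifold, and we take for $\theta$ an arc length on it.
\end{proof}

\section{Reducing subspaces}\label{sec:reducing}

\begin{definition}
A non-zero subspace $K\subset\T_x$ is \emph{reducing} if, for every $k$, the tensor $R_k$ takes values in $K$ whenever one argument lies in $K$, and vanishes whenever two arguments do.
\end{definition}

By analyticity the holonomy algebra is spanned by the $R_k$. Hence a reducing subspace extends to a parallel subbundle over $\widetilde M$. Taylor expansion along geodesics shows that all its fibres are reducing.

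Let $\cL$ be the sum of all reducing subspaces, and let $\ell$ be its rank. It is a parallel subbundle over $M$, invariant under all local projective transformations. Each $R_k$ vanishes if more than $\ell$ of its arguments lie in $\cL$. At every point some $R_k$ is non-zero, so \eqref{eq:euler} shows that $E$ never lies in $\cL$.

\begin{lemma}\label{la:stable}
Let $g_j$ be bounded linear isomorphisms from $\T_x$ to Euclidean spaces. Suppose that $\det g_j\to0$ and that $g_j\cdot R_k$ is bounded for each $k$. Then $\ell\ge1$.
\end{lemma}

\begin{proof}
Let $\eps_j\to0$ be the least singular value of $g_j$. Let $K\ne0$ be the space of limits of sequences $e_j$ with $|g_je_j|\lesssim\eps_j$. If $m$ arguments of $R_k$ are such vectors $e_j$ and the others are fixed, then $|g_jR_k(\dots)|\lesssim\eps_j^m$. For $m=1$ the limit of the values lies in $K$, and for $m=2$ it is zero.
\end{proof}

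We call a sequence of local maps with a common source \emph{contracting} if the differentials at the source are bounded and their determinants tend to $0$. By Lemmas~\ref{la:discs} and~\ref{la:stable}, a contracting sequence of projective transformations forces $\ell\geq1$.

The orbits of $X$ are geodesics exactly if $A^2E\in\la E,AE\ra$. In that case $A$ induces an endomorphism $B$ of $\T/\la E,AE\ra=TM/\R X$ wherever $X\ne0$.

\begin{lemma}\label{la:vertical}
Suppose that $\z$ contains $fX$ with $f$ non-constant, or that $A^2E=0$ and $B=0$ on an open set. Then $\ell\ge1$.
\end{lemma}

\begin{proof}
Take coordinates $(x^1,x^2,v)$ with $X=\partial_v$, and Christoffel symbols independent of $v$. Let $a,b,c\in\{1,2\}$. In the first case the equation $\mathcal L_{fX}\Gamma^i_{jk}=\delta^i_j\psi_k+\delta^i_k\psi_j$ contains
\[
\Gamma^a_{vv}f_{,b}=\delta^a_b\psi_v,\qquad \Gamma^a_{vc}f_{,b}+\Gamma^a_{vb}f_{,c}=\delta^a_b\psi_c+\delta^a_c\psi_b .
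\]
So $\Gamma^a_{vv}=0$ and $\Gamma^a_{vb}$ is a multiple of $\delta^a_b$. In the second case this is part of the hypothesis. After a projective change, $\Gamma^a_{vb}=0$.

Next, $\Gamma^v_{vv}=0$. In the first case we now have $\psi=0$, and the component $(i,j,k)=(v,b,v)$ reads $\Gamma^v_{vv}f_{,b}=0$. In the second case $\Ric(X,X)=0$, so the two eigenvalues of $A$ on $\la E,AE\ra$ differ by $\Gamma^v_{vv}$.

The map $v\mapsto\eps v$ now multiplies $\Gamma^v_{ab}$ by $\eps$ and preserves the other symbols. Lemma~\ref{la:stable} applies to these maps as $\eps\to0$.
\end{proof}

\begin{lemma}\label{la:corank}
Let $\cK\subset\T$ be a parallel subbundle of corank $2$ that never contains $E$, with $\T/\cK$ flat. Let $\sigma\ne0$ be an analytic section of a flat bundle over $M^\sharp$. Assume that $\sigma$ is parallel along $\cK$, and homogeneous of negative integer degree in parallel frames. If $\varphi_s$ preserves these data, then $X$ is inessential.
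\end{lemma}

\begin{proof}
In a parallel frame of $\T/\cK$, the vector $E$ defines a submersion $\widetilde M\to\R P^1$ with totally geodesic fibres. Locally $\sigma$ comes from a germ of a section of $\mathcal O(-N)\otimes\C^m$ over $\C P^1$, with $N>0$. Let $S$ be the Riemann surface of all analytic continuations of this germ. The submersion lifts to a map $\widetilde M\to S$. The deck transformations and the flow act on $S$ by biholomorphisms.

As $\mathcal O(-N)$ has no non-zero global section, $S$ is not a sphere. By uniformisation it has a canonical connection, that of a complete flat or hyperbolic metric. The image of $\widetilde M$ is fixed by complex conjugation, so it lies in a geodesic of $S$. Apply Lemma~\ref{la:foliation} to the affine parameter of this geodesic.
\end{proof}

\begin{proposition}\label{prop:two}
If $\ell\ge2$, then $X$ is inessential.
\end{proposition}

\begin{proof}
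If $\ell=3$, then $\cL$ is an invariant splitting. If $\ell=2$, then $\cL$ is reducing or is the sum of two reducing lines. In both cases $R(\cL,\cdot)\T\subset\cL$ and $R(\cL,\cdot)\cL=0$.

Since $\cL+\R E$ has corank one, the bundles $\cL$ and $\T/\cL$ are flat. The Bianchi identity gives $R(\cL,\cL)=0$. Thus $R$ amounts to a non-zero section of the flat bundle $\cL^*\otimes(\T/\cL)^*\otimes(\T/\cL)^*\otimes\cL$. Its iterated derivatives along $\cL$ eventually vanish. Apply Lemma~\ref{la:corank} to the last one that does not.
\end{proof}

\section{Projective structures with $\ell=1$}\label{sec:one}

\subsection{The transverse structure}

In this section $\cL$ is a reducing line bundle, with local generator $e$. It projects to a non-singular foliation $L$ of $M$ by curves. Since $R(\cL,\cdot)\T\subset\cL$, the connection descends to the local leaf spaces of $\cL$ in $M^\sharp$. These are cones over the local leaf spaces of $L$. Bars denote objects on the quotients.

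If $\bar R\not\equiv0$, put $\tau=\bar R$. If $\bar R\equiv0$, then $R$ has values in $\cL$, and Ricci-flatness gives $R(e,\cdot)=0$. The Bianchi identities then give $R(\cdot,\cdot)e=0$ and $\nabla_eR=0$. So $\cL$ is flat and $R$ descends, and we put $\tau=R$. In both cases $\tau$ is non-zero and homogeneous of degree $-2$.

If $X$ is tangent to $L$, then $\bar A$ is a constant scalar $\beta$, and
\begin{equation}\label{eq:rankone}
A=\beta\,\mathrm{Id}+\xi\otimes e .
\end{equation}
Here $\xi$ is a nowhere vanishing covector and $\xi(e)$ is constant. The zeros of $X$ are the points with $\xi(E)=0$.

Let $\cS$ be the pseudogroup of local automorphisms of the quotient cones that preserve $\bar X$, and preserve $\tau$ up to a constant factor. If \eqref{eq:rankone} holds with $\xi(e)=0$, we also ask them to preserve $\ker\xi/\cL$. Let $\s$ be the Lie algebra of $\cS$, acting on the transversals of $L$. The pseudogroup $\cS$ contains the holonomy of $L$ and the flow of $\bar X$. Proposition~\ref{prop:gromov} holds for it, and so does Lemma~\ref{la:discs}, with $\tau$ in place of $R$.

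It suffices to find a transverse splitting that is invariant under the holonomy and under $\bar X$. An invariant transverse area gives one: it defines a dilation-invariant density $\mu$ on the quotient cone, and $\bar\nabla\mu=\alpha\otimes\mu$ with $\alpha(E)=-3$.

\begin{lemma}\label{la:transverse}
If $\cS$ contains a contracting sequence, then $X$ is inessential.
\end{lemma}

\begin{proof}
Define $\bar K$ and $\eps_j$ as in Lemma~\ref{la:stable}. If $\tau=\bar R$, then $\bar K$ is reducing for $\bar\nabla$.

If $\bar R\equiv0$, then $\bar K$ trivially extends to a parallel subbundle. Write $\tau_k=\bar\nabla^k\tau$. We have $g_j\cdot\tau_k(x)=\lambda_j\tau_k(y_j)$ with constants $\lambda_j$. By compactness there is $N$ such that $\tau_0,\dots,\tau_N$ have no common zero, so $|\lambda_j|\lesssim\eps_j^{-N-3}$. Hence every $\tau_k$ vanishes when more than $N+3$ of its arguments lie in $\bar K$.

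In both cases, take the sum of the images of $\bar K$ under the monodromy and the flow. As in Section~\ref{sec:reducing}, it never contains $E$. If it has rank $2$, it is an invariant splitting. If it has rank $1$, then $\tau$ is a section of a flat bundle, as in the proof of Proposition~\ref{prop:two}. Apply Lemma~\ref{la:corank} to its last non-zero derivative along $\bar K$.
\end{proof}

\emph{For the rest of this section we assume that $\cS$ contains no contracting sequence.}

\begin{lemma}\label{la:planar}
\begin{enumerate}
\item Each isotropy group of $\cS$ preserves a splitting, and so is linear. At a zero, a non-zero element of $\s$ is a saddle, a rotation or a shear $t\partial_u$.
\item An abelian subalgebra of $\s$ that is transitive at one point is transitive everywhere.
\item No geodesic orbit of an element of $\s$ joins two zeros.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma~\ref{la:discs} the isotropy group embeds in $GL(2,\R)$, so its unipotent radical has dimension at most one. As in Theorem~\ref{thm:local}, the radical fixes a non-empty affine space of splittings. The reductive quotient has a fixed point in this space. Linear fields of any other type generate contracting sequences.

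(2) Otherwise, follow the flows of the subalgebra towards a point where its rank drops. This gives a contracting sequence.

(3) The cone over the geodesic is a flat plane, on which the flow has two eigenvectors $e_\pm$. Flowing from $E=e_-+\eps e_+$ to $E=\eps e_-+e_+$ sends $\eps e_+$ to $e_+$. For small $\eps$ this contradicts Lemma~\ref{la:discs}.
\end{proof}

\begin{lemma}\label{la:easy}
If $\s$ is transitive everywhere, or nowhere, then $X$ is inessential.
\end{lemma}

\begin{proof}
In the transitive case, transport the splitting of Lemma~\ref{la:planar}(1) by $\cS$. If $\s=0$, the orbits and isotropy groups of $\cS$ are finite. Then $L$ is a Seifert fibration, $\bar X=0$, and there is an invariant transverse area.

Now let the generic orbits be curves. We view them as $L$-saturated surfaces in $M$. If $\s$ has a common zero, then $\dim\s=1$ by Lemma~\ref{la:planar}(1). Let $\Pi$ be the union of the isolated common zeros and their separatrices. It is compact, because the orbits are definable.

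At an isolated zero, the generator of $\s$ has three distinct eigenvalues on $\bar\T$, and $E$ belongs to the middle one, or to the only real one. The eigenvalues are constant along the separatrices. The corresponding eigen-covector is invariant, so it does not annihilate $E$ anywhere on $\Pi$. It gives an invariant splitting near $\Pi$.

On $M\setminus\Pi$, the orbits and the zero surfaces of shears form a non-singular foliation with compact leaves. Near a leaf, and on a double cover if necessary, take a first integral $t$ that vanishes simply on it. Choose $Z\in\s$ that either has no zero on the leaf or is a shear along it, and put $k=0$ or $k=1$ accordingly.

The isotropy of a generic orbit acts on its tangent line by $\pm1$, since otherwise the powers of some element would be contracting. Therefore $Z$ is single-valued up to sign near the leaf. The equation $\iota_Z\omega=t^k\,dt$ defines an invariant area $|\omega|$ there.

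Finally, glue these splittings by a partition of unity that is constant on the leaves and locally constant near $\Pi$.
\end{proof}

\subsection{Open orbits}

It remains to treat the case where $\s$ is transitive at some points but not at all of them. Since $\bar X$ is central in $\s$, Lemma~\ref{la:planar}(2) gives $\bar X=0$. So \eqref{eq:rankone} holds, and $\xi/\xi(E)$ is an invariant splitting outside the zeros of $X$. The zeros form closed surfaces. They are transverse to $L$ if $\xi(e)\ne0$ and tangent to $L$ if $\xi(e)=0$.

\begin{lemma}\label{la:source}
If $\xi(e)\ne0$, then $X$ has no zeros.
\end{lemma}

\begin{proof}
Suppose that there are zeros. They are all repelling or all attracting, since $\xi(e)$ is constant. So a leaf of $L$ meets the zero surface at most once. We contradict Poincar\'e recurrence by finding a finite invariant transverse measure of full support.

At a zero, the flow scales $\cL$ and acts trivially on $\bar\T$. If $\bar R\equiv0$, this forces all $R_k$ to vanish there. Hence $\bar R\not\equiv0$. Its Ricci tensor, or its Cotton tensor if the former vanishes, is a non-zero $\cS$-invariant covariant tensor $\vartheta$ on the transversals.

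The isotropy groups of the open orbits preserve an area. Otherwise one of them contains a saddle $S$ with eigenvalues $p,q$ such that $p+q\ne0$. Take eigenvectors of $\operatorname{ad}S$ in $\s$, of weights $-p$ and $-q$, that span the tangent plane. Their bracket has weight $-p-q$, which no 1-jet has. So they commute, contrary to Lemma~\ref{la:planar}(2).

Each open orbit therefore has an invariant measure $\nu$. We show that $\nu$ is finite near every point $o$ at which $\s$ is not transitive. By Lemma~\ref{la:planar}, one of three cases occurs.

\emph{(i) The point $o$ is not fixed and its isotropy contains a saddle $S$.} Some eigenvector of $\operatorname{ad}S$ is non-zero at $o$. In suitable coordinates the two fields are $\partial_u$ and $u\partial_u-\kappa t\partial_t$ with $\kappa>0$. So $\nu$ is a multiple of $|t|^{1/\kappa-1}dt\,du$.

\emph{(ii) The point $o$ is fixed and $\s=\sltwo$.} Then $\nu$ is a multiple of $dt\,du$.

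\emph{(iii) We have $\s=\la h,t\partial_u\ra$ with $[h,t\partial_u]=-t\partial_u$.} Then
\[
h=a(t)\,\partial_t+\big((1+a(t)/t)\,u+b(t)\big)\partial_u,\qquad a(0)=0 .
\]
Put $\kappa=-a'(0)$. Take a non-zero coefficient $f$ of $\vartheta$ with the largest number $i$ of factors $du$, and with $k$ factors $dt$. Invariance gives $f=f(t)$ and
\[
af'+\big(ka'+i(1+a/t)\big)f=0 .
\]
If $i=0$, then $fa^k$ is constant, which is impossible. So $\kappa=i/(m+i+k)$, where $m$ is the order of $f$ at $0$. Also $m+k>0$, because $t\partial_u$ does not preserve $du^{\otimes i}$ at $o$. Hence $0<\kappa<1$. The density of $\nu$ is comparable to $|t|^{1/\kappa-2}$, which is integrable.
\end{proof}

\begin{lemma}\label{la:shear}
If $\xi(e)=0$, then every component $D$ of the zero set has arbitrarily small invariant neighbourhoods that carry an invariant splitting and an invariant cut-off function.
\end{lemma}

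\begin{proof}
We may pass to finite covers of a neighbourhood and average afterwards. So let $D$ be a torus on which $L$ is orientable. The surface $D$ is totally geodesic. The curvature of its cone has the single component $R(e,f)f\in\cL$, which $\nabla_e$ annihilates. Therefore the Cotton tensor of $D$ vanishes, and $D$ is flat. The leaves of $L$ develop into lines through the point $[e]$, which is not in the developing image.

\emph{The foliation $L|_D$ is minimal or has only closed leaves.} If not, there is an annulus whose inner leaves spiral towards two closed leaves. Follow one of these in the direction of spiralling. The holonomy of $L$ is linear and contracts the direction tangent to $D$. Its powers are not contracting, so it expands the normal direction by a factor $\mu>1$.

By \eqref{eq:killing}, $\xi\otimes e$ is parallel along $D$. Hence the projective holonomy $\gamma$ of the annulus scales the affine parameter of the leaf by the same factor $\mu$. In affine coordinates in which the leaves are $u=\mathrm{const}$, we get $\gamma^{\pm1}(u,v)=(\lambda u,\mu v)$ with $\lambda<1<\mu$. A spiralling leaf develops towards the line $v=0$, which is the only $\gamma$-invariant line that misses $[e]$. So the two ends of an inner leaf develop to the same point of an affine line. This is impossible.

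It follows that the leaf space $\bar D$ of the universal cover of $D$ is a line, and that some element $\gamma\in\pi_1(D)$ acts on it without fixed points. The algebra $\s$ is tangent to $\bar D$.

It is transitive along $\bar D$. Indeed, at a fixed point it would contain a saddle. This saddle would also vanish at the $\gamma$-translates of that point, contrary to Lemma~\ref{la:planar}(3).

The fields that $\s$ induces on $\bar D$ have no double zeros, so they form a subalgebra of $\mathfrak{aff}(\R)$. The kernel of the restriction is at most a line of shears. Thus $\s$ has a full flag of ideals, and the exponential map of its simply connected group is a diffeomorphism.

The isotropy groups have finitely many components. So, after a further finite cover, $\pi_1(D)$ acts on the transverse structure along $\bar D$ through this group. The logarithms of its elements span an abelian subalgebra, which has no open orbit by Lemma~\ref{la:planar}(2).

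The field $Z=\log\gamma$ is therefore single-valued near $D$, has no zeros on $D$, and has a single-valued first integral $t$ that vanishes simply on $D$. Use the area defined by $\iota_Z\omega=dt$, and functions of $t$ as cut-offs.
\end{proof}

Gluing these splittings to $\xi/\xi(E)$, and collecting Lemmas~\ref{la:transverse}--\ref{la:shear}, we obtain the following.

\begin{proposition}\label{prop:one}
If $\ell=1$, then $X$ is inessential.
\end{proposition}

\section{Projective structures with $\ell=0$}\label{sec:zero}

Throughout this section $\ell=0$. In particular there is no contracting sequence of projective transformations.

\subsection{Commuting pairs of vector fields}

We shall use the following estimate. Fix an ordered basis $(e_i)$ and linear isomorphisms $g_j$. Let $\eps_i=\eps_i(j)$ be the distance from $g_je_i$ to the span of $g_je_1,\dots,g_je_{i-1}$. Let $T$ be a vector-valued multilinear map with $g_j\cdot T$ bounded.

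Call a non-zero component $T^a_{b_1\dots b_m}$ \emph{extremal} if all components obtained from it by raising $a$ or lowering some of the $b_i$ vanish. Call a non-zero value $w=T(e_{b_1},\dots,e_{b_m})$ extremal if all values obtained by lowering indices vanish. Gram--Schmidt orthogonalisation does not change extremal components or values. They therefore satisfy
\begin{equation}\label{eq:extremal}
\eps_a\lesssim\eps_{b_1}\cdots\eps_{b_m},\qquad\text{respectively}\qquad |g_jw|\lesssim\eps_{b_1}\cdots\eps_{b_m}.
\end{equation}
Starting from any non-zero component or value, these moves lead to an extremal one.

\begin{lemma}\label{la:nonsingular}
Let $Z\in\z$, and suppose that $X$ and $Z$ span a totally geodesic foliation on an open set. Then it extends to a non-singular analytic foliation of $\widetilde M$.
\end{lemma}

\begin{proof}
The plane field $\la X,Z\ra$ is meromorphic, so its singular set has dimension at most one. Near any point $y$, its leaves extend to totally geodesic discs of uniform size that are tangent to $X$ and $Z$.

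Suppose that no two of these discs cross. Take a generic geodesic through $y$, transverse to a limit of discs. Along it the plane field is meromorphic in one variable, hence analytic. Exponentiating these planes gives the extension near $y$.

Suppose now that two discs cross. They do so along a geodesic contained in the singular set, so infinitely many nearby discs contain the same geodesic. On it the commuting fields $X$ and $Z$ are linearly dependent. Let $Y\neq0$ be a constant combination that vanishes there, and let $Y'$ be an independent combination.

In normal coordinates $(t,u,v)$ that linearise $Y$, the geodesic is the $v$-axis and the leaves are the planes through it. So $Y=\lambda(t\partial_t+u\partial_u)+(at+bu)\partial_v$. Its flow is not contracting, hence $\lambda=0$, and we may take $Y=t\partial_v$. The field $Y'$ commutes with $Y$ and is tangent to the planes, so
\[
Y'=f(t,u)\,(t\partial_t+u\partial_u+v\partial_v)+f_1(t,u)\,\partial_v,\qquad f\not\equiv0 .
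\]
Let $m$ be the order of $f$ at the origin.

The trace-free Christoffel symbols are $Y$-invariant, hence polynomial in $v$. So the structure extends analytically to all $v\in\R$. If $m=0$, then $Y'$ has a source or sink on the extended axis. Lemma~\ref{la:stable} gives a reducing subspace there, and it continues back into $M$. This contradicts $\ell=0$.

Let $m\ge1$. Move a generic point to the origin along a segment, using the flows of $Y$ and $Y'$. On the leaf this is a contracting sequence, so the Cotton tensor of the leaf vanishes. On a flat surface the wedge product of two projective fields is a cubic. As $Y\wedge Y'$ has order $m+2$, we get $m=1$. With respect to the flag formed by $Y$ and the leaf, $(\eps_1,\eps_2,\eps_3)\asymp(t,t^2,t)$. For the Weyl tensor, \eqref{eq:extremal} would give $t^2\lesssim t^3$. So the Weyl tensor vanishes, a contradiction.
\end{proof}

The next lemma shows that an unbounded shear along a totally geodesic foliation does not help a sequence to avoid Lemma~\ref{la:stable}.

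\begin{lemma}\label{la:graded}
Let $R(x)\ne0$. Let $g_j\in\cZ$ send $x$ to points converging to $y$, and carry a totally geodesic foliation $F$ near $x$ to a fixed non-singular analytic one near $y$. If the differentials are bounded on $F_x$ and on $T_xM/F_x$, then their determinants do not tend to $0$.
\end{lemma}

\begin{proof}
Suppose that they do. Then $\|g_j\|\to\infty$, since the sequence is not contracting.

Let $W\subset\T_x$ be the preimage of $F_x$. The splitting in the proof of Lemma~\ref{la:foliation} cuts out a complement $V$ of $E$ in $W$, which does not depend on $\theta$. So the planes $g_jV$ are uniformly transverse to $E$, and $\gamma_j=g_j|_V$ is bounded. Fix a vector $n\notin W$. Since the leaf is totally geodesic, each $R_k$ maps arguments in $W$ to $W$.

\emph{First case: $\det\gamma_j\to0$.} Choose $e\in V\setminus0$, in the kernel of $\lim\gamma_j/\|\gamma_j\|$ if this kernel is non-zero. Use a basis $(e,f,E,n)$ with $f\in V$. Then all $\eps_i$ are bounded, $\eps_1\to0$ and $\eps_3\asymp1$. Moreover $|\gamma_jw|\gtrsim\eps_1$ for each fixed $w\in V\setminus0$.

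Put $K=\R e$ if $\eps_1/\eps_2\to0$, and $K=V$ if $\eps_2\lesssim\eps_1$. Consider an extremal component of $R_k$ with a lower index in $K$ and the upper index $a$ outside $K$. If $a=4$, another lower index equals $4$. In every case \eqref{eq:extremal} fails. So $R_k$ takes values in $K$ when one argument lies in $K$.

An extremal value $w$ with two arguments in $K$ would lie in $K$ and satisfy $|\gamma_jw|\lesssim\eps_1^2$, which is impossible. Thus $K$ is reducing, contrary to $\ell=0$.

\emph{Second case: $\gamma_j^{-1}$ is bounded.} There are $w_j\in W$ with $g_j(n-w_j)\to0$, and $|w_j|\to\infty$. Let $e=\lim w_j/|w_j|$. By Lemma~\ref{la:discs}, $e$ is not a multiple of $E$. Complete $E,e$ to a basis $E,e,f$ of $W$.

For $a,b\in W$ write $R(n,a)b=\alpha(a,b)\,n+w(a,b)$ with $w(a,b)\in W$. The image of $R(n-w_j,a)b$ under $g_j$ tends to $0$. Therefore
\begin{equation}\label{eq:second}
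\alpha(a,b)\,w_j+w(a,b)-R(w_j,a)b\longrightarrow0 .
\end{equation}
Dividing by $|w_j|$ gives $R(e,a)b=\alpha(a,b)e$. Hence $\alpha(e,\cdot)=0$ and $0=\Ric(f,b)=2\alpha(f,b)$. So $\alpha=0$ and $R(W,W)W=0$.

Now \eqref{eq:second} gives $R(n,W)W=0$, and the Bianchi identity gives $R(W,W)n=0$. Finally, the fixed vector $R(n,a)n=R(n-w_j,a)(n-w_j)$ has images tending to $0$, so it vanishes. Thus $R(x)=0$, a contradiction.
\end{proof}

\begin{lemma}\label{la:leaves}
Let $Z\in\z$, and let $F$ be the foliation spanned by $X$ and $Z$ where $X\wedge Z\ne0$. The set of points whose leaf contains a path converging to a zero of $X\wedge Z$ has empty interior.
\end{lemma}

\begin{proof}
Following the flows of $X$ and $Z$ along such a path gives maps $g_j$ that are bounded on $F_x$ and degenerate on it. They are not contracting, so they are unbounded. By Lemmas~\ref{la:discs} and~\ref{la:geodesic} the leaf is totally geodesic.

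If this happens on an open set, then $F$ extends without singularities by Lemma~\ref{la:nonsingular}. The $g_j$ preserve each leaf, so they are bounded on $T_xM/F_x$. This contradicts Lemma~\ref{la:graded}.
\end{proof}

\subsection{Vector fields with geodesic orbits}

\begin{lemma}\label{la:orbits}
Suppose that the orbits of $X$ are geodesics and that $A$ has constant eigenvalues. Then $X$ is inessential, or $A$ is nilpotent and $B\ne0$ on a dense open set.
\end{lemma}

\begin{proof}
There is a constant monic quadratic polynomial $q$ with $q(A)E=0$. Differentiating with \eqref{eq:killing} gives $q(A)v=-R(v,X)X$. Hence $\tr q(B)=0$, and $q(A)=0$ at the zeros of $X$.

If $A$ is nilpotent, apply Lemma~\ref{la:vertical}. Assume that it is not. Then $X$ has no zeros: at a zero, $q$ would have distinct real roots and the flow would be contracting in one time direction.

Suppose that a root $\lambda$ of $q$ is not an eigenvalue of $B$. Then the image of $A-\lambda$ is a hyperplane, possibly complex, that does not contain $E$. The real part of its normalised covector is an invariant splitting.

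Otherwise, $\tr q(B)=0$ and $\tr A=0$ show that $q$ has distinct roots $\lambda_1,\lambda_2$, each a double eigenvalue of $A$. Let $\T\otimes\C=V_1\oplus V_2$ be the decomposition into generalised eigenspaces, and write $E=E_1+E_2$. The components $E_i$ vanish nowhere. Call a vector $e\ne0$ \emph{polynomial} if
\begin{equation}\label{eq:poly}
R_{k+m}(\underbrace{e,\dots,e}_{m},\dots)=0\qquad\text{for all $k\ge0$ and $m\ge3k+11$.}
\end{equation}

\emph{At almost every point, $V_1$ or $V_2$ contains a polynomial vector.} By Fatou's lemma, at almost every $x$ the determinants of $g_j=\varphi_{s_j}$ are bounded for some sequence $s_j\to\infty$. By properness the least singular value $\eps_j$ tends to $0$, and $\|g_j\|\lesssim\eps_j^{-3}$. Define $K$ as in Lemma~\ref{la:stable}. For $e\in K\otimes\C$, the left side of \eqref{eq:poly} is a limit of terms of size $O(\eps_j^{\,m-1-3(k+3)})$, so it vanishes. The space $K$ is $A$-invariant, so $K\otimes\C$ meets $V_1$ or $V_2$.

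\emph{The vectors $E_1$ and $E_2$ are nowhere polynomial.} The cone over an orbit of $X$ is a flat plane. In a parallel frame on it, invariance under the flow gives
\[
R_k(E_2+sE_1)=s^{\Pi}\cdot R_k(E),\qquad \Pi=\frac{A-\lambda_2}{\lambda_1-\lambda_2}.
\]
If $E_1$ is polynomial, the left side is a polynomial in $s$. Then only non-negative eigenvalues of $\Pi$ occur in $R_k$. For real $\lambda_i$ this says that $V_1$ is reducing, contrary to $\ell=0$. For non-real $\lambda_i$, conjugation gives the same for $\mathrm{Id}-\Pi$. But $\mathrm{Id}$ acts on $R_k$ as $-(k+2)$, so all $R_k$ would vanish.

We may assume that $V_1$ contains polynomial vectors over a set of positive measure. Let $(E_1,f)$ be a local analytic frame of $V_1$. For $e=f+zE_1$, the equations \eqref{eq:poly} are polynomials in $z$ with analytic coefficients. At each point, one of them has a non-vanishing leading coefficient.

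Their monic greatest common divisor over the field of meromorphic germs has positive degree. It divides a monic polynomial with holomorphic coefficients, so its own coefficients are holomorphic. The mean of its roots therefore defines an invariant analytic line in $V_1$, complementary to $E_1$. Its sum with $V_2$ is a hyperplane that does not contain $E$, and we obtain an invariant splitting as before.
\end{proof}

\subsection{Finite isotropy}

Let $d$ be the largest dimension of a $\cZ$-orbit. We call a point \emph{generic} if its orbit has dimension $d$ and neither $X$ nor $R$ vanishes there. At a generic point the isotropy algebra acts trivially on the normal space of the orbit.

\begin{lemma}\label{la:finite}
The isotropy groups of $\cZ$ at generic points are infinite.
\end{lemma}

\begin{proof}
Suppose that they are finite. Then the flow acts properly on each generic orbit. For $d=2$ the generic orbits are thus non-compact surfaces, which contradicts Lemma~\ref{la:leaves}.

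Let $d=1$. The generic trajectories are definable, so they converge to zeros of $X$. At a zero, the real split part of $X$ belongs to $\z$ and is not contracting. So it is zero or has eigenvalues of both signs. Hence the trajectories that converge to zeros fill a null set, a contradiction.

Let $d=3$, and let $\Omega$ be a component of an open orbit. It is not compact. The algebra $\z$ is 3-dimensional and has a non-trivial centre. It is not abelian, since approaching the frontier of $\Omega$ would then give a contracting sequence. So $\z=\la X,e,h\ra$ with $[h,e]=X$ or $[h,e]=e$.

A finite cover $\Omega'$ of $\Omega$ is modelled on the simply connected group of $\z$. It has an invariant closed form $\theta$ with $\theta(X)=\theta(e)=0$ and $\theta(h)=1$. Near each point of $M$ the cover $\Omega'$ has finitely many branches. So a partition of unity gives a field with $\theta=1$ that is a bounded combination of local fields of $\z$. Such a field cannot leave the orbit in finite time, hence it is complete.

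It follows that $\Gamma=\pi_1(\Omega')$ is an extension of an abelian group by the fundamental group $\Gamma_0$ of a leaf of $\ker\theta$. The leaf is a translation surface on which $X$ is complete and acts properly. Its universal cover is therefore a strip or a plane, and $\Gamma_0$ is trivial or generated by one translation transverse to $X$.

We claim that $\Gamma$ fixes some $Z\in\z\setminus\R X$. If $[h,e]=X$, the commutators lie in $\Gamma_0$ and are translations along $X$, so $\Gamma$ is abelian. If $[h,e]=e$ and $\Gamma_0$ is trivial, then $\Gamma$ is abelian too. In both cases the claim follows. If $[h,e]=e$ and $\Gamma_0$ is not trivial, then $\Gamma$ normalises $\Gamma_0$ and so fixes $e$.

Thus $Z$ is single-valued and bounded on $\Omega'$, and the differentials of the flow are bounded on $F=\la X,Z\ra$.

Suppose that $\la X,Z\ra$ is an ideal, so that we may take $Z=e$. The flow preserves $\theta$, so it is bounded on $TM/F$. It preserves $X\wedge e\wedge h$, which vanishes on the frontier, so its determinants tend to $0$. As in Lemma~\ref{la:leaves}, the foliation $F$ is totally geodesic and extends without singularities. This contradicts Lemma~\ref{la:graded}.

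Otherwise $[h,e]=e$ and we may take $Z=h$. The leaves of $F$ are then the levels of a definable function, namely a coefficient of $h$ in the invariant frame. Each leaf contains a trajectory, so it has a frontier point outside $\Omega$. There $X\wedge Z=0$, because a definable leaf meets a flow box in finitely many plaques. This contradicts Lemma~\ref{la:leaves}.
\end{proof}

\subsection{Infinite isotropy}

\begin{proposition}\label{prop:zero}
If $\ell=0$, then $X$ is inessential.
\end{proposition}

\begin{proof}
By Lemma~\ref{la:finite}, the isotropy algebra at a generic point $x$ is non-zero. It is algebraic and fixes $X(x)$.

\smallskip
\emph{Step 1: semisimple isotropy.} Suppose that it contains a split or elliptic element $S\ne0$. As $S$ is not contracting, its eigenvalues on $TM/\R X$ are distinct and non-zero. So the orbit of $x$ is open, and $A$ has constant eigenvalues. The trajectory of $x$ lies in the zero set of $S$, so it is a geodesic. No non-zero nilpotent $B$ commutes with $S$. By Lemma~\ref{la:orbits}, $X$ is inessential.

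From now on the generic isotropy algebras consist of nilpotent elements.

\smallskip
\emph{Step 2: a totally geodesic foliation.} The isotropy acts non-trivially on $TM/\R X$ over a dense open set. Otherwise this bundle would have a local $\z$-invariant frame. An isotropy field would then project to zero on the local space of trajectories, which Lemma~\ref{la:vertical} excludes.

So the isotropy acts on $TM/\R X$ by shears. Let $F\supset\R X$ be the plane field given by their fixed line. It is a $\cZ$-invariant foliation, tangent to the orbits.

Let $Y$ be an isotropy field at $x$ that acts by a non-trivial shear. Lemma~\ref{la:geodesic}, applied to its flow, gives a totally geodesic surface tangent to $F_x$ and invariant under $X$ and $Y$. This surface is the leaf of $x$.

To see this, work on the local space of trajectories. There $F$ is spanned by a $\z$-invariant vector field, so the projection of $Y$ vanishes along the leaf $\{t=0\}$ of $x$. It equals $tY_0$, where $Y_0$ is non-zero and, by nilpotency, tangent to the leaf. So the leaf is the only invariant curve through the point.

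If $d=2$, the leaves are the orbits. The generic ones are compact by Lemma~\ref{la:leaves}, and $F$ is non-singular by Lemma~\ref{la:nonsingular}. So $X$ is inessential by Lemma~\ref{la:foliation}.

From now on $d=3$, and $A$ has constant eigenvalues. If the orbits of $X$ are geodesics, we may assume by Lemma~\ref{la:orbits} that $A$ is nilpotent and $B\ne0$. Then $B$ maps $TM/F$ onto $F/\R X$. Let $\z_0\subset\z$ be the ideal of fields tangent to $F$.

\smallskip
\emph{Step 3: bounds along $F$.} Let $g_j\in\cZ$ have a generic source $x$ and be bounded on $T_xM/F_x$. In the following two situations, the $g_j$ can be made bounded on $F_x$ by composing them with elements of the isotropy.
\begin{itemize}
\item[(a)] The orbits of $X$ are not geodesics. Then $F$ is spanned by the projections of $AE$ and $A^2E$, which are invariant vector fields defined on all of $M$.
\item[(b)] The orbits are geodesics and the isotropy algebra acts non-trivially on $F_x$. The $g_j$ preserve $X$. They commute with $B$, so they are bounded on $F_x/\R X$. The remaining shear is cancelled by the isotropy.
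\end{itemize}

\smallskip
\emph{Step 4: the case $\z_0\ne\R X$.} By Lemma~\ref{la:vertical}, $\z_0$ is transitive on the generic leaves. By Lemma~\ref{la:nonsingular}, $F$ is a non-singular foliation of $M$. Moreover $\dim\z/\z_0=1$. Otherwise some field would fix a leaf and dilate the leaf space, and subtracting an element of $\z_0$ would give non-nilpotent isotropy.

One of (a) and (b) holds. Suppose not. Then $\z_0$ acts on each generic leaf through a 2-dimensional algebra with centre, so it is abelian. Choose coordinates $(\theta,y)\in\R\times\R^2$ in which its elements are translations $y\mapsto y+\eta(\theta)$, the constant ones included, with $X$ constant. The geodesics transverse to $F$ satisfy
\[
y''=a(\theta)+b(\theta)y'+C(\theta)(y',y').
\]
Invariance gives $C(\eta',\cdot)=0$. For an isotropy field, $\eta'$ is transverse to $X$. As in Lemma~\ref{la:vertical}, the identity $A^2E=0$ then gives $C(X,X)=0$. Hence $C=0$, and Lemma~\ref{la:stable} applies to the maps $y\mapsto\eps y$. This contradicts $\ell=0$.

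If the generator of $\z/\z_0$ were tangent to a leaf, we could approach this leaf from an open orbit with derivatives on $TM/F$ tending to $0$. By Step~3 this contradicts Lemma~\ref{la:graded}. So the generator is everywhere transverse to $F$, and Lemma~\ref{la:foliation} applies to its time parameter.

\smallskip
\emph{Step 5: the case $\z_0=\R X$.} The quotient $\z/\z_0$ acts faithfully on a line and has dimension at least $3$. So $\z=\sltwo\oplus\R X$. The isotropy algebra at a generic point $x$ is spanned by $N_x+\kappa X$, with $N_x\in\sltwo$ nilpotent and $\kappa\in\{0,1\}$.

\emph{The value $\kappa=0$ does not occur.} In that case a finite cover $\Omega'$ of an open orbit is modelled on $(\R^2\setminus0)\times\R$, with $X$ along the second factor. The Euler field $V$ of the first factor is invariant. It is a bounded combination of local fields of $\sltwo$, so it is bounded and complete.

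As $X$ is complete too, $\Gamma=\pi_1(\Omega')$ is an extension of an abelian group by a group $\Gamma_0$ that acts freely and properly on a sector of the universal cover of $\R^2\setminus0$. We claim that $\Gamma_0$ is cyclic. If the sector has a boundary ray, then $\Gamma_0$ is a discrete subgroup of a connected Borel group. If not, we argue as in \cite{CaMa}. Every element of $SL(2,\R)$ maps some unit vector to a unit vector, so only finitely many elements of $\Gamma_0$ displace the angle by less than a given amount. The claim follows in both cases.

Thus $\Gamma$ is virtually nilpotent, and a subgroup of finite index fixes some $Y\in\sltwo\setminus0$. On a finite cover the flow preserves the bounded fields $X$, $V$ and $Y$, which generically form a frame. So $\varphi_s$ has bounded differentials at a generic point. By properness it is contracting, a contradiction.

\emph{Let $\kappa=1$.} Then $\sltwo$ acts locally freely at generic points, and the isotropy acts by a single Jordan block. Its fixed curves are the trajectories, so these are geodesics and (b) holds.

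Suppose that $\cZ$ is transitive on $M$. Its isotropy group is 1-dimensional with finitely many components. By Theorem~\ref{thm:local} and averaging it fixes a splitting, so $X$ is inessential.

Suppose that $\cZ$ is not transitive. The algebra $\sltwo$ has no fixed point, because it has no 3-dimensional representation with an open orbit. It has no 1-dimensional orbit, because the field $s^2\partial_s$ on such an orbit contradicts Theorem~\ref{thm:local}. So the non-open orbits of $\sltwo$ form closed surfaces. Let $D$ be one of them. The meromorphic plane field $F$ has an invariant singular set of dimension at most one, so it is non-singular. The algebra $\sltwo$ is transitive on its local leaf spaces.

If the isotropy of $\sltwo$ on $D$ is semisimple, then $D$ has no invariant vector field, and $X$ vanishes on $D$. The nilpotent linear part of $X$ defines an invariant line field on $D$. So the Killing form makes $D$ a closed Lorentzian surface of non-zero constant curvature. This contradicts the Gauss--Bonnet theorem.

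Let the isotropy on $D$ be nilpotent. Near a point of $D$, let $U$ be the analytic vector field that agrees on each leaf of $F$ with the unit nilpotent element of the stabiliser of that leaf. It vanishes on $D$. At generic points $X=\pm|N_x|\,U$, and $X$ vanishes on $D$ to order at most one. So $|N_x|$ is bounded below.

The Killing form gives the invariant 1-form $Y(x)\mapsto\la N_x,Y\ra$, for $Y\in\sltwo$. Its kernel is $F$, and its norm is comparable to $|N_x|$. Hence a sequence $g_j$ approaching $D$ from an open orbit is bounded on $TM/F$. It preserves the wedge product of a basis of $\sltwo$, which vanishes on $D$, so $\det g_j\to0$. By Step~3 this contradicts Lemma~\ref{la:graded}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Suppose that $M$ is not flat, and let $X$ be a projective vector field. If its flow is relatively compact, averaging gives an invariant connection. Otherwise the standing assumptions of Section~\ref{sec:prelim} hold. According as $\ell\ge2$, $\ell=1$ or $\ell=0$, Proposition~\ref{prop:two}, \ref{prop:one} or~\ref{prop:zero} gives an invariant connection. So $X$ is inessential. \qed

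\end{document}
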